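\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,hyperref}
\usepackage[margin=25truemm]{geometry}
\usepackage[shortlabels]{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\Bz}{\mathbb B}
\newcommand{\Cz}{\mathbb C}
\newcommand{\Ez}{\mathbb E}
\newcommand{\Fz}{\mathbb F}
\newcommand{\Nz}{\mathbb N}
\newcommand{\Pz}{\mathbb P}
\newcommand{\Zz}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\diag}{diag}
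\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Complete selflessness, $\cZ$-stability and quasitraces]
{Complete selflessness, $\cZ$-stability and quasitraces\\
for Thompson's group $F$ and beyond}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give group-theoretic criteria for complete selflessness and for
$\cZ$-stability of a reduced group C*-algebra, both of which apply to
Thompson's group $F$. We also show that quasitraces on $C_\lambda^*(G)$ are
traces for every discrete group $G$, and that $C_\lambda^*(G)\otimes\cZ$ is
selfless for every countable C*-simple group $G$.
\end{abstract}

\maketitle

\section{Introduction}

Bruce and Geffen \cite{BG} showed that the reduced C*-algebra of Thompson's
group $F$ is selfless and absorbs the Jiang--Su algebra $\cZ$. Their proof
rests on two theorems of OpenAI, the nonamenability of $F$ \cite{OAIF} and the
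Kirchberg--R{\o}rdam character criterion \cite{OAIKR}, and on the behaviour of
$F$ near the endpoints of $[0,1]$. Our first result replaces selflessness by
Ozawa's stronger notion of complete selflessness, and replaces $F$ by a large
class of groups. For a group $G$ of homeomorphisms and an open set $U$, the
\emph{rigid stabiliser} $G_U$ consists of the elements that fix every point
outside $U$.

\begin{theorem}\label{thm:interval}
Let $G$ be a countable group of homeomorphisms of $[0,1]$ or of the circle such
that $G_U$ is nonamenable for every nonempty open set $U$. Then
$C_\lambda^*(G)$ is completely selfless. If $G$ fixes a point at which its group
of germs is amenable, then $C_\lambda^*(G)$ is also $\cZ$-stable. In
particular, $C_\lambda^*(F)$ is completely selfless and $\cZ$-stable.
\end{theorem}

This follows from an algebraic criterion, whose proof does not use
\cite{OAIKR}. Call a group $M$ \emph{ample} if it contains the free group
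$\Fz_2$, or if there is a nonamenable group $K$ such that $M$ contains
arbitrarily large finite families of pairwise commuting copies of $K$. For
$S\subseteq G$, call a subgroup $M\leq G$ \emph{$S$-localised} if, for each
$s\in S$, either $s$ centralises $M$ or $sMs^{-1}$ centralises $M$.

\begin{theorem}\label{thm:criterion}
Let $G$ be a countable group.
\begin{enumerate}[(i)]
\item Suppose that $G$ is C*-simple and has an $S$-localised ample subgroup for
every finite $S\subseteq G$. Then $C_\lambda^*(G)$ is completely selfless.
\item Let $N$ be a normal subgroup with $G/N$ amenable. Suppose that for every
finite $S\subseteq G$ some $S$-localised ample subgroup is centralised by
$S\cap N$. Then $C_\lambda^*(G)$ is $\cZ$-stable.
\end{enumerate}
\end{theorem}

Much of \cite{BG} is devoted to showing that $C_\lambda^*(F)$ has only one
normalised quasitrace. We prove that linearity of quasitraces needs no
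assumption on the group.

\begin{theorem}\label{thm:quasitraces}
If a nonamenable discrete group $G$ acts on a unital C*-algebra $B$, then every
quasitrace on $B\rtimes_rG$ is a trace. For every discrete group $G$, every
quasitrace on $C_\lambda^*(G)$ is a trace.
\end{theorem}

\begin{theorem}\label{thm:stable}
Let $G$ be a nontrivial countable C*-simple group. Then
$C_\lambda^*(G)\otimes\cZ$ is selfless. The algebra $C_\lambda^*(G)$ is selfless
if and only if its Cuntz semigroup is almost unperforated; in particular, it is
selfless whenever it is $\cZ$-stable.
\end{theorem}

\subsection*{Selflessness and C*-simplicity}
A tracial C*-probability space that is selfless in Robert's sense is simple and
monotracial, and has stable rank one and strict comparison
\cite[Theorem~3.1]{RobertSelfless}. Problem~XCI of \cite{STW} asks whether
$C_\lambda^*(G)$ is selfless for every nontrivial C*-simple group $G$. Positive
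answers are known for free groups \cite{AGKP}, acylindrically hyperbolic groups
\cite{Ozawa}, linear groups \cite{Vig}, groups with a faithful extreme boundary
\cite{Arimoto}, free Burnside groups of large odd exponent \cite{Cascioli}, and
finitely generated groups with rapid decay \cite{ACW}.
Theorem~\ref{thm:stable} gives a positive answer for all countable groups after
tensoring with $\cZ$; for exact groups this follows from
\cite[Theorem~3]{Ozawa}. We have not been able to remove the factor $\cZ$, and
Problem~XCI itself remains open.

Ozawa introduced complete selflessness in order to treat tensor products without
assuming exactness \cite[Section~6]{Ozawa}. It is strictly stronger than
selflessness, since no nuclear tracial C*-probability space has it. It was known
for Thompson's group $V$ \cite[Appendix~A]{Arimoto} but, to our knowledge, not
for $F$. Theorem~\ref{thm:criterion} also covers branch groups and topological
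full groups whose rigid stabilisers contain $\Fz_2$
(Corollary~\ref{cor:homeo}); compare the stable rank one theorem of Kerr and
Petrakos \cite{KP}. Part~(ii) contains both the $\cZ$-stability theorem of
\cite{BG} and Omland's criterion for $\cZ$-stability of $C_\lambda^*(G)$
\cite[Theorem~2.1]{Omland}, which is the case where $N=G$ and the ample
subgroups are free.

\subsection*{Quasitraces without exactness}
Haagerup proved that quasitraces on unital exact C*-algebras are traces
\cite[Theorem~5.11]{Haagerup}. This fails in general: OpenAI constructed a unital
C*-algebra $B$ with a normalised quasitrace and no tracial state \cite{OAIQT}.
Theorem~\ref{thm:quasitraces} shows that no reduced group C*-algebra, exact or
not, has a nonlinear quasitrace. Its first assertion characterises
nonamenability. Indeed, if $G$ is amenable and acts trivially on this algebra
$B$, then $B\rtimes_rG$ maps onto $B$ and inherits a nonlinear quasitrace.

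\subsection*{Outline of the proofs of Theorems~\ref{thm:interval}
and~\ref{thm:criterion}}
Ozawa's method, which builds on \cite{HP}, obtains free semicircular elements
from ping-pong sets that are allowed to overlap a little. Our task is to find
such sets in a group like $F$, which has no nonabelian free subgroup \cite{BS}.
A nonamenable group $K$ plays ping-pong on its boundary only on average. In a
large direct power of $K$, we define the ping-pong sets by a majority vote among
the coordinates. This gives arbitrarily many players, while the number of
players that fail at any one point stays bounded
(Proposition~\ref{prop:tables}). The mechanism resembles list recovery in coding
theory. Commuting copies are also exploited in \cite[Lemma~4.1]{BG}, there to
make commutators small.

These sets yield approximate copies of $\cZ$, which we make central by the
Bernoulli shift argument of \cite[Section~3.2]{BG}. For complete selflessness, we
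play in several conjugates of a localised subgroup at once. This handles the
group elements that displace the subgroup, and Powers averaging handles the
remaining ones.

\subsection*{Outline of the proofs of Theorems~\ref{thm:quasitraces}
and~\ref{thm:stable}}
Suppose that positive contractions $a_1,\dots,a_n$ have sum at least $\beta1$,
and let $p<\beta$ be a positive integer. We construct a rectangular matrix over
$\Cz[G]$ showing that, for some $k$, the direct sum of $k$ copies of
$a_1\oplus\dots\oplus a_n$ Cuntz dominates $pk$ copies of the unit
(Proposition~\ref{prop:matrix}). This forces quasitraces to be additive. The use
of rectangular matrices goes back to \cite{Haagerup,HT}, where the norm estimates
for scalar matrices require exactness. We instead split the matrix into two parts
by means of the boundary action. One part can be computed exactly. The other is
sparse, and is controlled by a restricted isometry property in the sense of
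\cite{CT}. Splittings of this kind are familiar from work on Dixmier's problem;
see \cite{GGMT,OAIDixmier}. Theorem~\ref{thm:stable} then follows from results
of R{\o}rdam and Robert, as in the last step of \cite{BG}.

\section{Preliminaries}

Groups are discrete, tensor products are minimal, and $\cU$ is a fixed free
ultrafilter on $\Nz$. We write $A^{\cU}$ for the norm ultrapower of $A$ and
$\tau_G$ for the canonical trace on $C_\lambda^*(G)$. For $E\subseteq G$, let
$P_E$ be the projection of $\ell^2(G)$ onto $\ell^2(E)$, so that
$\lambda_gP_E=P_{gE}\lambda_g$. We shall use that the norm of an operator on
$\ell^2(G)$ with nonnegative matrix entries is an increasing function of those
entries.

\subsection{Boundaries and averaging}

Let $K$ be a nonamenable group and $X$ its Furstenberg boundary; see
\cite{Glasner} and \cite[Section~2]{BKKO}. This is a compact Hausdorff $K$-space
with more than one point, and the weak* closure of the orbit of any probability
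measure on $X$ contains all point masses. In particular, $X$ is infinite.
Amenable normal subgroups of $K$, such as the centre, act trivially on $X$. The
following consequence is standard.

\begin{lemma}\label{lem:contraction}
Let $U_1,\dots,U_r\subseteq X$ be nonempty open sets and let $\eps>0$. There are
arbitrarily large integers $k$ for which one can find $t_{b,j}\in K$, with
$1\leq b\leq r$ and $1\leq j\leq k$, such that
\[
|\{j:t_{b,j}x\notin U_b\}|\leq\eps k\qquad(x\in X,\ 1\leq b\leq r).
\]
\end{lemma}

\begin{proof}
Fix $b$, and choose a continuous $f\colon X\to[0,1]$ that vanishes outside $U_b$
and equals $1$ at some point $x_0$. Suppose that the convex hull of the
functions $x\mapsto f(tx)$, $t\in K$, misses the open convex set
$\{h:\min h>1-\eps\}$. The Hahn--Banach theorem then gives a probability measure
$\nu$ with $\int f(tx)\,d\nu(x)\leq1-\eps$ for all $t$. This is impossible, as
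$\delta_{x_0}\in\overline{K\nu}$. Hence some convex combination, which we may
take to have rational weights, exceeds $1-\eps$ everywhere. Writing it as a
uniform average gives the required list for $b$. Repeating the lists gives them
a common length, as large as we wish.
\end{proof}

We also need a symmetric form of Powers averaging.

\begin{lemma}\label{lem:powers}
Let $G$ be C*-simple, let $S\subseteq G\setminus\{1\}$ be finite, and let
$\eps>0$. There are $t_1,\dots,t_p\in G$ such that
\[
\Bigl\|\frac1{2p}\sum_{i=1}^p
\bigl(\lambda_{t_i^{-1}st_i}+\lambda_{t_ist_i^{-1}}\bigr)\Bigr\|\leq\eps
\qquad(s\in S).
\]
\end{lemma}

\begin{proof}
By \cite{HaagerupNew,Kennedy}, for every $a\in C_\lambda^*(G)$ the scalar
$\tau_G(a)1$ is a norm limit of averages of conjugates $\lambda_h^*a\lambda_h$.
Taking $a=\sum_{s\in S}\lambda_s$ and comparing matrix entries, we obtain
$h_1,\dots,h_k$ with $\|k^{-1}\sum_i\lambda_{h_i^{-1}sh_i}\|\leq\eps$ for all
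$s\in S$. The same bound holds for the list of the $k^2$ elements $h_ih_j^{-1}$,
and inversion permutes this list.
\end{proof}

\subsection{Quasitraces and comparison}\label{subsec:quasitraces}

A quasitrace on a unital C*-algebra $A$ always means a bounded $2$-quasitrace
\cite[Definition~3.1]{Haagerup}. Thus $q\colon A\to\Cz$ is linear on abelian
C*-subalgebras, satisfies $q(x^*x)=q(xx^*)\geq0$, satisfies
$q(a+ib)=q(a)+iq(b)$ for selfadjoint $a,b$, and extends to $M_2(A)$ with the same
properties. It is normalised if $q(1)=1$. By \cite[Corollary~3.4]{Haagerup}, $q$
has compatible order-preserving extensions to quasitraces on all $M_n(A)$, which
we also denote by $q$. They satisfy $q(\diag(a_1,\dots,a_n))=\sum_iq(a_i)$ for
positive $a_i$, and $q(Z^*Z)=q(ZZ^*)$ for rectangular matrices $Z$ over $A$.

The Cuntz semigroup of a $\cZ$-stable C*-algebra is almost unperforated
\cite[Theorem~4.5]{Rordam}. For a simple unital C*-algebra with a tracial state,
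almost unperforation is equivalent to strict comparison by normalised
quasitraces; see \cite{Rordam,ERS}.

\subsection{The Jiang--Su algebra}\label{subsec:Z}

An \emph{approximate embedding} of $\cZ$ in a unital C*-algebra $A$ is a sequence
of unital completely positive maps $\psi_n\colon\cZ\to A$ such that
$\|\psi_n(zw)-\psi_n(z)\psi_n(w)\|\to0$ for all $z,w$. We use the following
results.
\begin{enumerate}[(a)]
\item $\cZ$ embeds unitally in $C_\lambda^*(\Fz_2)$
\cite[Proposition~4.2 and Remark~4.3]{ThW}.
\item A unital homomorphism $\cZ\to A^{\cU}$ lifts to a sequence of unital
completely positive maps \cite{CE}. A subsequence is then an approximate
embedding.
\item Every finite or countably infinite tensor power of $\cZ$ is isomorphic to
$\cZ$. A separable unital C*-algebra $A$ is $\cZ$-stable if it has an approximate
embedding with $\|[a,\psi_n(z)]\|\to0$ for all $a\in A$ and $z\in\cZ$
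\cite[Corollary~1.11 and Theorem~2.2]{TW}.
\item If $\sigma$ is an action of a countable amenable group on $\cN\cong\cZ$,
there is an approximate embedding in $\cN$ with
$\|\sigma_g(\psi_n(z))-\psi_n(z)\|\to0$ for all $g$ and $z$. Indeed, $\sigma$ is
cocycle conjugate to $\sigma\otimes\id_{\cZ}$ by \cite[Theorem~C]{SzaboSI} (see
also \cite{Sato}), so \cite[Corollary~3.8]{SzaboSSA} and \cite{CE} apply.
\end{enumerate}

\subsection{Selflessness and complete selflessness}

Let $\tau$ be a faithful tracial state on a unital C*-algebra $A$. The pair
$(A,\tau)$ is \emph{selfless} if, for some C*-probability space $(C,\kappa)$ with
$C\neq\Cz$, the diagonal embedding of $A$ into an ultrapower extends to a
state-preserving embedding of the reduced free product $(A,\tau)*(C,\kappa)$. It
is \emph{completely selfless} if this embedding can be chosen so that, for every
C*-algebra $D$, the induced map from the algebraic tensor product $(A*C)\odot D$
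to the corresponding ultrapower of $A\otimes D$ is continuous for the minimal
norm \cite[Section~6]{Ozawa}.

Robert proved that an infinite-dimensional simple unital monotracial C*-algebra
is selfless if it has strict comparison with respect to its trace
\cite[Theorem~1.1]{RobertComparison}. For complete selflessness we use Ozawa's
isometry criterion \cite{Ozawa}, and recall its proof in the form we need.

\begin{lemma}[Ozawa]\label{lem:ozawa}
Let $G$ be a nontrivial countable group and $A=C_\lambda^*(G)$. Suppose that
contractions $W_k\in\Bz(\ell^2(G))$ satisfy
\[
\dist(W_k+W_k^*,A)\to0,\qquad
\|W_k^*\lambda_gW_k-\tau_G(\lambda_g)1\|\to0\quad(g\in G).
\]
Then $(A,\tau_G)$ is completely selfless.
\end{lemma}

\begin{proof}
Let $\cT$ be the Toeplitz algebra, with its vacuum state and generating isometry
$\ell$, and put $C=C^*(1,\ell+\ell^*)$. The reduced free product $A*\cT$ is the
Toeplitz--Pimsner algebra of the correspondence $L^2(A,\tau_G)\otimes A$. For
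unital $D$, tensoring the Fock module with $D$ identifies $(A*\cT)\otimes D$ with
the Toeplitz--Pimsner algebra of $L^2(A,\tau_G)\otimes A\otimes D$ over
$A\otimes D$. It is therefore the universal C*-algebra generated by $A\otimes D$
and an element $\ell\otimes1$ subject to
\[
(\ell\otimes1)^*c(\ell\otimes1)=1\otimes(\tau_G\otimes\id)(c)
\qquad(c\in A\otimes D);
\]
see \cite[Section~4.6]{BO}. The class of $(W_k\otimes1)_k$ satisfies this
relation for $c=\lambda_g\otimes d$, and hence for all $c$. We obtain a
homomorphism $(A*\cT)\otimes D\to(\Bz(\ell^2(G))\otimes D)^{\cU}$, which maps
$(A*C)\otimes D$ into $(A\otimes D)^{\cU}$. For $D=\Cz$, the resulting map
$A*C\to A^{\cU}$ is injective and trace preserving, because $A*C$ is simple and
monotracial \cite[Theorem~2]{Dykema}. The homomorphisms for general $D$ give the
required continuity. A nonunital $D$ may be replaced by its unitisation.
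\end{proof}

\section{From commuting subgroups to $\cZ$-stability and complete selflessness}

\subsection{Ping-pong by majority vote}

Put $I_n=\{\pm1,\dots,\pm n\}$, and let a group $M$ act on a set $\Sigma$. An
\emph{$(n,L)$-table} for this action consists of elements $y_\alpha\in M$ and
pairwise disjoint sets $C_\alpha\subseteq\Sigma$, indexed by $\alpha\in I_n$, such
that $y_{-\alpha}=y_\alpha^{-1}$ and
\[
|\{\alpha\in I_n:y_\alpha x\notin C_\alpha\}|\leq L\qquad(x\in\Sigma).
\]
A table \emph{in $M$} is one for the left translation action on $M$. Tables pull
back along equivariant maps. They are a variant of the configurations in Ozawa's
property $\mathrm P_{\mathrm{PHP}}$ \cite{Ozawa}.

\begin{proposition}\label{prop:tables}
Let an ample group $M$ act on a set $\Sigma$, with all stabilisers contained in
the centre of $M$. There is a constant $L$ such that the action has an
$(n,L)$-table for every $n$.
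\end{proposition}

\begin{proof}
If $M$ contains $\Fz_2$, it contains a free group $\Fz_\infty$ with basis
$y_1,y_2,\dots$. This subgroup acts freely on $\Sigma$, so there is an equivariant
map $\Sigma\to\Fz_\infty$. Pulling back the sets of reduced words with a given
first letter gives $(n,1)$-tables.

Otherwise, let $K$ be as in the definition of ampleness, and let $X$ be its
Furstenberg boundary. Apply Lemma~\ref{lem:contraction} to two disjoint nonempty
open sets $U_1,U_2$, with $\eps=1/8$. Put
$\Omega=\{1,2\}\times\{1,\dots,k\}$. For $\eta=(b,j)\in\Omega$, write
$t_\eta=t_{b,j}$ and $U_\eta=U_b$. Let $\mu$ be the uniform probability measure on
$\Omega^2$. For every $z\in X$, the set
\[
\Delta_z=\{(\eta,\eta')\in\Omega^2:t_\eta t_{\eta'}^{-1}z\notin U_\eta\}
\]
satisfies $\mu(\Delta_z)\leq1/8$. None of these choices depends on $n$.

\emph{Step 1: the sets.} Fix $n$, and give $J=\Omega^{I_n}$ its uniform
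probability measure $\Pz$. The group $K^J$ acts coordinatewise on $X^J$. Define
$y_\alpha\in K^J$ and $C_\alpha\subseteq X^J$ by
\[
y_\alpha(\omega)=t_{\omega_\alpha}t_{\omega_{-\alpha}}^{-1},\qquad
C_\alpha=\bigl\{x\in X^J:
\Pz\{\omega:x(\omega)\in U_{\omega_\alpha}\}>3/4\bigr\}.
\]
Then $y_{-\alpha}=y_\alpha^{-1}$. A point of $C_\alpha\cap C_\beta$ would force
$U_{\omega_\alpha}=U_{\omega_\beta}$ with probability greater than $1/2$. For
$\alpha\neq\beta$ this probability equals $1/2$, so the sets are pairwise
disjoint.

\emph{Step 2: the number of failures.} Fix $x\in X^J$. Let $\Lambda$ be a
nonempty set of indices, all of the same sign, with $y_\alpha x\notin C_\alpha$
for $\alpha\in\Lambda$. The pairs $(\omega_\alpha,\omega_{-\alpha})$,
$\alpha\in\Lambda$, are independent with law $\mu$. Let $\mu_\omega$ be their
empirical distribution. Each of the $|\Omega|^2$ coordinates of $\mu_\omega-\mu$
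has mean zero and variance at most $|\Omega|^{-2}|\Lambda|^{-1}$, so
\[
\Ez\|\mu_\omega-\mu\|_1\leq|\Omega|\,|\Lambda|^{-1/2}.
\]
For $\alpha\in\Lambda$, the pair $(\omega_\alpha,\omega_{-\alpha})$ lies in
$\Delta_{x(\omega)}$ with probability at least $1/4$. Averaging over $\Lambda$
gives
\[
\frac14\leq\Ez\,\mu_\omega(\Delta_{x(\omega)})
\leq\frac18+|\Omega|\,|\Lambda|^{-1/2}.
\]
Hence $|\Lambda|\leq64|\Omega|^2$. Counting both signs, we have an $(n,L)$-table
for $K^J\curvearrowright X^J$ with $L=128|\Omega|^2$.

\emph{Step 3: transfer to $\Sigma$.} A choice of $|J|$ commuting copies of $K$
gives a homomorphism $\pi\colon K^J\to M$ that is injective on each factor. If
$\pi(g)$ is central, then taking commutators with one factor at a time shows that
each $g(\omega)$ is central in $K$. Thus the stabilisers for the action of $K^J$
on $\Sigma$ act trivially on $X^J$. Working orbit by orbit, we obtain a
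$K^J$-equivariant map $\Sigma\to X^J$. The elements $\pi(y_\alpha)$ and the
preimages of the $C_\alpha$ form the required table.
\end{proof}

The next estimate follows \cite{HP,Ozawa}.

\begin{lemma}\label{lem:isometry}
Given an $(n,L)$-table $(y_\alpha,C_\alpha)$ in a group $G$, put
\[
W=\frac1{\sqrt{2n}}\sum_{\alpha\in I_n}P_{C_\alpha}\lambda_{y_\alpha},\qquad
x=\frac1{\sqrt{2n}}\sum_{\alpha\in I_n}\lambda_{y_\alpha}.
\]
Then $1-L/(2n)\leq W^*W\leq1$ and $\|x-W-W^*\|\leq(L+1)/\sqrt{2n}$.
\end{lemma}

\begin{proof}
By disjointness, $W^*W$ is diagonal, and its entry at $g$ is the proportion of
indices with $y_\alpha g\in C_\alpha$. Next,
\[
\sqrt{2n}\,(x-W-W^*)=\sum_\alpha(1-P_{C_\alpha})\lambda_{y_\alpha}
-\sum_\alpha\lambda_{y_\alpha}P_{C_{-\alpha}}.
\]
Each column of this selfadjoint operator has $\ell^1$-norm at most $L+1$, so the
Schur test applies.
\end{proof}

\subsection{Absorption of the Jiang--Su algebra}

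\begin{lemma}\label{lem:localZ}
If $M$ is ample, then $\cZ$ has an approximate embedding in $C_\lambda^*(M)$.
\end{lemma}

\begin{proof}
For each $n$, split a $(2n,L)$-table in $M$ into two $(n,L)$-tables, and apply
Lemma~\ref{lem:isometry} to both. This gives isometries
$W_1,W_2\in\Bz(\ell^2(M))^{\cU}$ with orthogonal ranges such that
$W_i+W_i^*\in C_\lambda^*(M)^{\cU}$. The creation operators $\ell_1,\ell_2$ on the
full Fock space of $\Cz^2$ are a universal pair of isometries with orthogonal
ranges. We therefore have a unital homomorphism
\[
C^*(1,\ell_1+\ell_1^*,\ell_2+\ell_2^*)\longrightarrow C_\lambda^*(M)^{\cU}.
\]
Its domain is the reduced free product of two copies of $C([-2,2])$ with the
semicircle law \cite[Section~2.6]{VDN}. Each factor contains a Haar unitary, so
the domain contains $C_\lambda^*(\Fz_2)$ unitally. Now use (a) and (b) of
Subsection~\ref{subsec:Z}.
\end{proof}

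\begin{proof}[Proof of Theorem~\ref{thm:criterion}(ii)]
Write $A=C_\lambda^*(G)$. Choose finite sets $S_k$ increasing to $G$, and
$S_k$-localised ample subgroups $M_k$ centralised by $S_k\cap N$. The set
\[
H=\{g\in G:g\text{ centralises }M_k\text{ for $\cU$-almost all }k\}
\]
is a subgroup containing $N$. If $g\notin H$, then $gM_kg^{-1}$ centralises $M_k$
for $\cU$-almost all $k$.

By Lemma~\ref{lem:localZ} and separability of $\cZ$, there is an approximate
embedding $(\zeta_k)$ in $A$ with $\zeta_k(\cZ)\subseteq C_\lambda^*(M_k)$. It
defines a unital homomorphism $\zeta\colon\cZ\to A^{\cU}$. The map
$\Ad(\lambda_g)\circ\zeta$ depends only on $gH$, and distinct cosets give maps
with commuting ranges. As $\cZ$ is nuclear, these maps combine to a unital
homomorphism
\[
\Theta\colon\cN=\bigotimes_{G/H}\cZ\longrightarrow A^{\cU},\qquad
\Theta\circ\sigma_g=\Ad(\lambda_g)\circ\Theta,
\]
where $\sigma$ is the action permuting the factors.

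The normal subgroup $N\leq H$ acts trivially on $G/H$, so $\sigma$ factors through
the amenable group $G/N$. Since $\cN\cong\cZ$, fact (d) gives an asymptotically
$\sigma$-invariant approximate embedding $(\psi_n)$ in $\cN$. Then
$(\Theta\circ\psi_n)$ is an approximate embedding in $A^{\cU}$ that asymptotically
commutes with each $\lambda_g$. By (b), we can lift $\Theta$ to unital completely
positive maps $\Theta_k\colon\cN\to A$. A diagonal choice of $k(n)$ makes
$(\Theta_{k(n)}\circ\psi_n)$ an approximate embedding in $A$ that asymptotically
commutes with each $\lambda_g$, and hence with each element of $A$. Fact (c)
completes the proof.
\end{proof}

\subsection{Proof of complete selflessness}

We first arrange that the sets of a table remain disjoint under prescribed
translations.

\begin{lemma}\label{lem:separated}
Suppose that $G$ has an $S$-localised ample subgroup for every finite $S$, and let
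$R\subseteq G$ be finite. There is a constant $L$ such that, for every $n$, some
$(n,L)$-table $(y_\alpha,C_\alpha)$ in $G$ has the following properties for all
$g\in R$:
\begin{enumerate}[(i)]
\item $gC_\alpha\cap C_\beta=\varnothing$ whenever $\alpha\neq\beta$;
\item if $gC_\alpha\cap C_\alpha\neq\varnothing$, then $g$ commutes with
$y_\alpha$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $d=|R|$ and $R_1=R\cup R^{-1}\cup\{1\}$. Let $M$ be an $R_1^{2d}$-localised
ample subgroup, and let $H$ be its centraliser in $G$.

\emph{Step 1: a finite family of conjugates.} Start with
$\cV=\{H\}\subseteq G/H$. Whenever some $g\in R$ moves a point $v\in\cV$, but sends
no point of $\cV$ to a different point of $\cV$, add $gv$ to $\cV$. Each $g$ is
used at most once. The process thus ends with a finite set $\cV$ of cosets
represented in $R_1^d$, such that each $g\in R$ either fixes $\cV$ pointwise or
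sends some point of $\cV$ to a different point of $\cV$.

For $v=hH$ and $m\in M$, the element $\iota_v(m)=hmh^{-1}$ is independent of the
representative $h$. If $v=hH$ and $v'=h'H$ are distinct, with $h,h'\in R_1^d$, then
$s=h^{-1}h'$ lies in $R_1^{2d}\setminus H$, and so
\begin{equation}\label{eq:commute}
sMs^{-1}\subseteq H.
\end{equation}
In particular, the groups $\iota_v(M)$, $v\in\cV$, commute pairwise.

\emph{Step 2: coordinates on $G$.} The group $M$ acts on $\Sigma=H\backslash G$ by
$m\cdot Hx=Hmx$, and every stabiliser equals the centre $M\cap H$ of $M$. For
$v=hH$, define $\phi_v\colon G\to\Sigma$ by $\phi_v(x)=Hh^{-1}x$. For $g,x\in G$,
$m\in M$ and distinct $v,v'\in\cV$, we have
\[
\phi_{gv}(gx)=\phi_v(x),\qquad
\phi_v(\iota_v(m)x)=m\cdot\phi_v(x),\qquad
\phi_v(\iota_{v'}(m)x)=\phi_v(x).
\]
The last identity follows from \eqref{eq:commute}.

\emph{Step 3: the table.} Let $L_0$ be the constant of
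Proposition~\ref{prop:tables} for $M\curvearrowright\Sigma$. Index an
$(n|\cV|,L_0)$-table for this action as $(m_{\alpha,v},D_{\alpha,v})$, where
$\alpha\in I_n$, $v\in\cV$ and $m_{-\alpha,v}=m_{\alpha,v}^{-1}$. Put
\[
y_\alpha=\prod_{v\in\cV}\iota_v(m_{\alpha,v}),\qquad
C_\alpha=\bigcap_{v\in\cV}\phi_v^{-1}(D_{\alpha,v}).
\]
Since $\phi_v(y_\alpha x)=m_{\alpha,v}\cdot\phi_v(x)$, this is an $(n,L)$-table in
$G$ with $L=|\cV|L_0$.

Suppose that $g\in R$, $x\in C_\alpha$ and $gx\in C_\beta$. For every $v\in\cV$ with
$gv\in\cV$, we have
\[
\phi_v(x)=\phi_{gv}(gx)\in D_{\alpha,v}\cap D_{\beta,gv},
\]
which forces $\alpha=\beta$ and $gv=v$. By Step~1, $g$ must fix $\cV$ pointwise.
Hence $\alpha=\beta$, and $g$ commutes with $y_\alpha$ because
$g\iota_v(m)g^{-1}=\iota_{gv}(m)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}(i)]
Fix a finite set $S\subseteq G\setminus\{1\}$ and $\eps>0$. By
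Lemma~\ref{lem:ozawa}, it is enough to find a contraction $W$ with
\begin{equation}\label{eq:goal}
\|W^*W-1\|\leq\eps,\qquad\dist(W+W^*,C_\lambda^*(G))\leq\eps,\qquad
\|W^*\lambda_sW\|\leq\eps\quad(s\in S).
\end{equation}
Take $t_1,\dots,t_p$ from Lemma~\ref{lem:powers}, and extend this list
periodically. Put $Q=\{1,t_1,\dots,t_p\}$, and apply Lemma~\ref{lem:separated} to
$R=Q^{-1}(S\cup\{1\})Q$, with $n$ a multiple of $p$. For $1\leq i\leq n$, set
\[
z_i=t_iy_i,\qquad z_{-i}=y_{-i}t_i^{-1},\qquad E_i=t_iC_i,\qquad E_{-i}=C_{-i}.
\]
By part (i) of that lemma, $sE_\alpha\cap E_\beta=\varnothing$ for
$s\in S\cup\{1\}$ and $\alpha\neq\beta$. For a given $x\in G$, the condition
$z_ix\in E_i$ fails for at most $L$ values of $i$. The condition
$z_{-i}x\in E_{-i}$ fails for at most $pL$ values, since $t_i^{-1}x$ takes at most
$p$ values. Thus $(z_\alpha,E_\alpha)$ is an $(n,(p+1)L)$-table. Let $W$ be the
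associated operator from Lemma~\ref{lem:isometry}. The first two inequalities in
\eqref{eq:goal} hold for large $n$.

For $s\in S$, the disjointness above gives
\[
W^*\lambda_sW=\frac1{2n}\sum_{\alpha\in I_n}
P_{z_\alpha^{-1}(E_\alpha\cap sE_\alpha)}\lambda_{z_\alpha^{-1}sz_\alpha}.
\]
We now use part (ii) of Lemma~\ref{lem:separated}. If the term with index $i>0$ is
nonzero, then $t_i^{-1}st_i$ commutes with $y_i$, so
$z_i^{-1}sz_i=t_i^{-1}st_i$. If the term with index $-i$ is nonzero, then $s$
commutes with $y_i$, so $z_{-i}^{-1}sz_{-i}=t_ist_i^{-1}$. The matrix entries of
$W^*\lambda_sW$ are therefore nonnegative and bounded by those of the average in
Lemma~\ref{lem:powers}. This proves the last inequality in \eqref{eq:goal}.
\end{proof}

\subsection{Groups of homeomorphisms and wreath products}

\begin{corollary}\label{cor:homeo}
Let $G$ be a countable group of homeomorphisms of a nonempty Hausdorff space, with
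$G_U$ ample for every nonempty open set $U$. Then $C_\lambda^*(G)$ is completely
selfless. It is $\cZ$-stable if $G$ fixes a point at which its group of germs is
amenable.
\end{corollary}

\begin{proof}
A countable group of homeomorphisms of a Hausdorff space with nonamenable rigid
stabilisers is C*-simple \cite[Corollary~1.3]{LBMB}. Let $S\subseteq G$ be finite
and let $U_0$ be a nonempty open set. Shrinking $U_0$ once for each element of $S$,
we find a nonempty open $U\subseteq U_0$ such that each $s\in S$ either fixes $U$
pointwise or satisfies $sU\cap U=\varnothing$. Then $G_U$ is $S$-localised, and
Theorem~\ref{thm:criterion}(i) applies.

For the second assertion, let $N$ consist of the elements that are trivial near
the fixed point, so that $G/N$ is the group of germs. Take $U_0$ to be a
neighbourhood of that point on which $S\cap N$ acts trivially, and apply
Theorem~\ref{thm:criterion}(ii).
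\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:interval}]
Given a nonempty open set $U$, choose an open arc $I\subseteq U$ with distinct
endpoints, and a nontrivial $g\in G_I$. The map $g$ is increasing on $I$, so a
small open interval $I'$ around a point moved by $g$ has pairwise disjoint images
$g^jI'$, $j\in\Zz$. The groups $g^jG_{I'}g^{-j}\leq G_U$ are pairwise commuting
copies of a nonamenable group. Thus $G_U$ is ample, and
Corollary~\ref{cor:homeo} applies.

Every rigid stabiliser in $F$ contains a copy of $F$ \cite[Lemma~4.4]{CFP}, and so
is nonamenable by \cite{OAIF}. The group of germs of $F$ at $0$ is $\Zz$.
\end{proof}

\begin{remark}
The hypothesis on rigid stabilisers passes to larger groups of homeomorphisms.
Hence $C_\lambda^*(G)$ is completely selfless for every countable group $G$ of
homeomorphisms of $[0,1]$ or of the circle that contains the standard copy of $F$,
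such as Thompson's group $T$. If $G$ consists of increasing piecewise linear or
piecewise projective maps of $[0,1]$, with finitely many pieces, then its group of
germs at $0$ is solvable, and $C_\lambda^*(G)$ is also $\cZ$-stable. Some extra
hypothesis is needed for the latter conclusion, as $C_\lambda^*(T)$ is not
$\cZ$-stable \cite[Section~1]{BG}.
\end{remark}

\begin{corollary}
Let $K$ be a nontrivial countable C*-simple group and $\Gamma$ a countably infinite
group. Then $C_\lambda^*(K\wr\Gamma)$ is completely selfless, and it is
$\cZ$-stable if $\Gamma$ is amenable.
\end{corollary}

\begin{proof}
The normal subgroup $N=\bigoplus_\Gamma K$ is C*-simple and has trivial
centraliser, so $K\wr\Gamma$ is C*-simple by \cite[Theorem~1.4]{BKKO}. Given a
finite set $S$ of elements $(f,\gamma)$, choose an infinite set $E\subseteq\Gamma$
that avoids the supports of these $f$ and satisfies $\gamma E\cap E=\varnothing$
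for each $\gamma\neq1$ that occurs. The subgroup $\bigoplus_EK$ is ample,
$S$-localised and centralised by $S\cap N$.
\end{proof}

\section{Linearity of quasitraces and selflessness after $\cZ$-stabilisation}

This section is independent of the previous one.

\subsection{Incoherent bases}

We need a standard restricted isometry estimate, and include its proof.

\begin{lemma}\label{lem:bases}
Let $m\geq2$ and $0<\delta<1$. There is $\eps>0$ such that, for all sufficiently
large $l$, one can find $ml$ vectors $w_j\in\Cz^l$ with
\[
\sum_jw_jw_j^*=m1_l,\qquad
\Bigl\|\sum_{j\in O}w_jw_j^*\Bigr\|\leq1+\delta
\quad\text{whenever }|O|\leq\eps l.
\]
\end{lemma}

\begin{proof}
Put $\theta=\delta/m$, and choose $0<\eps<1$ so small that
$(81e/\eps)^{2\eps}(1-\theta^2/4)<1$. Let $d=\lfloor\eps l\rfloor$. The unit sphere
of each $d$-dimensional coordinate subspace of $\Cz^l$ has a $1/4$-net with at
most $81^d$ points. The union $\mathcal E$ of these nets satisfies
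\[
|\mathcal E|\leq\binom ld81^d\leq(81e/\eps)^{\eps l}.
\]
Let $V_1,\dots,V_m$ be independent Haar-distributed unitary $l\times l$ matrices.
For unit vectors $x,y$ and $i\neq i'$, the probability that
$|\langle V_ix,V_{i'}y\rangle|>\theta/2$ is $(1-\theta^2/4)^{l-1}$. For large $l$,
a union bound gives a choice of the $V_i$ for which this happens for no
$x,y\in\mathcal E$ and no $i\neq i'$. By the net property, every submatrix of
$V_{i'}^*V_i$ with at most $d$ rows and $d$ columns then has norm at most $\theta$.

Let the $w_j$ be the columns of $V_1,\dots,V_m$. The Gram matrix of at most $d$ of
them is a block matrix with at most $m$ block rows. Its diagonal blocks are
identities, and its other blocks have norm at most $\theta$. Its norm is thus at
most $1+m\theta=1+\delta$.
\end{proof}

\subsection{A rectangular matrix over the group algebra}

\begin{proposition}\label{prop:matrix}
Let a nonamenable group $G$ act on a unital C*-algebra $B$, and put
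$A=B\rtimes_rG$. Let $a_1,\dots,a_n\in A$ be positive contractions with
$\sum_ia_i\geq\beta1$, and let $p<\beta$ be a positive integer. There are $k\geq1$
and $Y\in M_{nk,pk}(A)$ such that $Y^*aY$ is invertible, where
$a=\diag(a_1,\dots,a_n)\otimes1_k$.
\end{proposition}

\begin{proof}
Take a faithful regular representation of $A$ on $\cH=\cH_0\otimes\ell^2(G)$. The
projections $P_E$ act on the second factor and commute with $B$.

\emph{Step 1: the choices.} Choose an integer $m\geq n$ with $\beta(m-2)>pm$. Then
choose $0<\delta<1$ so small that
\begin{equation}\label{eq:gap}
\gamma\coloneqq(\beta-n\delta)(m-2)-nm\delta>(1+\delta)pm.
\end{equation}
Put $r=pm$, and let $\eps$ be given by Lemma~\ref{lem:bases}. Choose a finite set
$S\subseteq G$ containing $1$, and selfadjoint elements
$a_i'\in\sum_{s\in S}B\lambda_s$ with $\|a_i-a_i'\|\leq\delta$.

The Furstenberg boundary $X$ of $G$ is infinite. We can thus choose points
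$x_1,\dots,x_r\in X$, and open neighbourhoods $U_b$ of them, such that
$sU_b\cap U_{b'}=\varnothing$ for $s\in S$ and $b\neq b'$. Put
$E_b=\{g\in G:gx_1\in U_b\}$ and $P_b=P_{E_b}$. Then
\begin{equation}\label{eq:orthogonal}
P_{b'}cP_b=0\qquad\Bigl(b\neq b',\ c\in\sum_{s\in S}B\lambda_s\Bigr).
\end{equation}
Apply Lemma~\ref{lem:contraction} with error $\eps/m$ to obtain elements
$t_{b,j}\in G$, $1\leq j\leq k$, with $k$ so large that Lemma~\ref{lem:bases}
applies to $l=pk$. For every $g\in G$, the set
\[
O(g)=\{(b,j):t_{b,j}g\notin E_b\}
\]
has at most $rk\eps/m=\eps l$ elements. Enumerate the $ml=rk$ vectors of
Lemma~\ref{lem:bases} as $w_{b,j}$.

Finally, let $\xi$ be a primitive $r$th root of unity, let $e_1,\dots,e_k$ be the
standard basis of $\Cz^k$, and put
\[
v_{b,j}=(\xi^b,\xi^{2b},\dots,\xi^{nb})\otimes e_j\in\Cz^n\otimes\Cz^k.
\]
Since $r\geq n$, we have $\sum_{b,j}v_{b,j}v_{b,j}^*=r1_{nk}$. Define operators from
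$\Cz^l\otimes\cH$ to $\Cz^n\otimes\Cz^k\otimes\cH$ by
\[
Y=\sum_{b,j}v_{b,j}w_{b,j}^*\otimes\lambda_{t_{b,j}},\qquad
Y_1=\sum_{b,j}v_{b,j}w_{b,j}^*\otimes P_b\lambda_{t_{b,j}},\qquad Y_0=Y-Y_1.
\]
The matrix $Y$ has entries in $\Cz[G]\subseteq A$.

\emph{Step 2: an upper bound for $Y_0$.} The projection
$Q_{b,j}=\lambda_{t_{b,j}}^*(1-P_b)\lambda_{t_{b,j}}$ corresponds to the set
$\{g:(b,j)\in O(g)\}$. Hence
\[
D\coloneqq\sum_{b,j}w_{b,j}w_{b,j}^*\otimes Q_{b,j}
\]
acts on $\Cz^l\otimes\cH_0\otimes\delta_g$ as
$\sum_{(b,j)\in O(g)}w_{b,j}w_{b,j}^*$, and so $0\leq D\leq1+\delta$. The operator
$Y_0$ is the product of the row with entries $v_{b,j}\otimes\lambda_{t_{b,j}}$ and
the column with entries $w_{b,j}^*\otimes Q_{b,j}$. Therefore
\begin{equation}\label{eq:upper}
\|Y_0\|^2\leq\Bigl\|\sum_{b,j}v_{b,j}v_{b,j}^*\Bigr\|\,\|D\|\leq(1+\delta)pm.
\end{equation}

\emph{Step 3: a lower bound for $Y_1$.} Let $c=\diag(c_1,\dots,c_n)\otimes1_k$, with
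$c_i\in\sum_{s\in S}B\lambda_s$, and expand $Y_1^*cY_1$. Terms with $j\neq j'$
vanish because $e_j\perp e_{j'}$, and terms with $b\neq b'$ vanish by
\eqref{eq:orthogonal}. As the powers of $\xi$ have modulus one, what remains is
\[
Y_1^*cY_1=\sum_{b,j}w_{b,j}w_{b,j}^*\otimes
\lambda_{t_{b,j}}^*P_b\Bigl(\sum_{i=1}^nc_i\Bigr)P_b\lambda_{t_{b,j}}.
\]
Taking $c_i=1$ gives $Y_1^*Y_1=n(m-D)$, so $\|Y_1\|^2\leq nm$. Taking $c_i=a_i'$
gives
\[
Y_1^*cY_1\geq(\beta-n\delta)(m-D)\geq(\beta-n\delta)(m-2).
\]
For this choice $\|a-c\|\leq\delta$, and hence $Y_1^*aY_1\geq\gamma$.

Since $\|a\|\leq1$, this and \eqref{eq:upper} show that
\[
\|a^{1/2}Y\eta\|\geq\bigl(\sqrt\gamma-\sqrt{(1+\delta)pm}\,\bigr)\|\eta\|
\qquad(\eta\in\Cz^l\otimes\cH).
\]
The constant is positive by \eqref{eq:gap}. Thus $Y^*aY$ is invertible as an
operator, and therefore in the C*-algebra $M_{pk}(A)$.
\end{proof}

\subsection{Proof of linearity}

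\begin{lemma}\label{lem:inequality}
Let $A$ be as in Proposition~\ref{prop:matrix}, and let $q$ be a normalised
quasitrace on $A$. If positive contractions $c_1,\dots,c_n\in A$ satisfy
$\sum_ic_i\geq\beta1$ with $\beta>0$, then $\sum_iq(c_i)\geq\beta$.
\end{lemma}

\begin{proof}
Fix an integer $d>2/\beta$. For $-1\leq j<d$, define $f_j\colon[0,1]\to[0,1]$ by
$f_j(t)=\min\{1,\max\{0,dt-j\}\}$. Then
\[
f_{-1}=1,\qquad f_{j-1}f_j=f_j\quad(0\leq j<d),\qquad\sum_{j=0}^{d-1}f_j(t)=dt.
\]
The elements $f_j(c_i)$, for $1\leq i\leq n$ and $0\leq j<d$, have sum at least
$d\beta1$. Apply Proposition~\ref{prop:matrix} to them with
$p=\lceil d\beta\rceil-1$, obtaining $k$ and $Y$. Put
\[
a=\diag(f_j(c_i))_{i,j}\otimes1_k,\qquad
b=\diag(f_{j-1}(c_i))_{i,j}\otimes1_k,\qquad Z=a^{1/2}Y(Y^*aY)^{-1/2}.
\]
Then $Z^*Z=1_{pk}$ and $bZ=Z$, so $ZZ^*\leq b$. Using linearity of $q$ on each
$C^*(1,c_i)$, we obtain
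\[
pk=q(ZZ^*)\leq q(b)\leq k\sum_{i=1}^n\bigl(1+d\,q(c_i)\bigr).
\]
Hence $d\beta-1\leq n+d\sum_iq(c_i)$. Divide by $d$ and let $d\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:quasitraces}]
Let $G$ be nonamenable, and let $q$ be a quasitrace on $B\rtimes_rG$, which we may
assume to be normalised. Take positive elements $a,b$ with $a+b\leq1$.
Lemma~\ref{lem:inequality}, applied to $(a,b,1-a-b)$ with $\beta=1$, gives
$q(a)+q(b)\geq q(a+b)$. Applied to $(1-a,1-b,a+b)$ with $\beta=2$, it gives the
reverse inequality. By scaling and adding multiples of the unit, $q$ is additive
on all selfadjoint elements. It is therefore linear, and the identity
$q(x^*x)=q(xx^*)\geq0$ makes it a trace.

Taking $B=\Cz$ proves the second assertion for nonamenable groups. If $G$ is
amenable, then $C_\lambda^*(G)$ is nuclear, and \cite[Theorem~5.11]{Haagerup}
applies.
\end{proof}

\subsection{Proof of selflessness after $\cZ$-stabilisation}

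\begin{proof}[Proof of Theorem~\ref{thm:stable}]
The group $G$ is nonamenable, and $C_\lambda^*(G)$ is monotracial
\cite[Theorem~1.3]{BKKO}. Let $B$ be either $\Cz$ or $\cZ$, with the trivial action
of $G$. Then $A=B\otimes C_\lambda^*(G)=B\rtimes_rG$ is infinite-dimensional. It is
simple and monotracial because both factors are. By
Theorem~\ref{thm:quasitraces}, its tracial state is its only normalised
quasitrace. Subsection~\ref{subsec:quasitraces} now shows that $A$ has strict
comparison with respect to this trace exactly when its Cuntz semigroup is almost
unperforated. By \cite[Theorem~1.1]{RobertComparison} and
\cite[Theorem~3.1]{RobertSelfless}, this happens exactly when $A$ is selfless.
Almost unperforation holds whenever $A$ is $\cZ$-stable, and in particular when
$B=\cZ$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ACW} T. Amrutam, E. Chen and M. Wasilewski,
\emph{Spectral gap, rapid decay, and selflessness}, arXiv:2612.23190.

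\bibitem{AGKP} T. Amrutam, D. Gao, S. Kunnawalkam Elayavalli and G. Patchell,
\emph{Strict comparison in reduced group C*-algebras},
Invent. Math. \textbf{242} (2025), 639--657.

\bibitem{Arimoto} R. Arimoto,
\emph{C*-selflessness of groups of homeomorphisms}, arXiv:2609.29399.

\bibitem{BKKO} E. Breuillard, M. Kalantar, M. Kennedy and N. Ozawa,
\emph{C*-simplicity and the unique trace property for discrete groups},
Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{126} (2017), 35--71.

\bibitem{BS} M. G. Brin and C. C. Squier,
\emph{Groups of piecewise linear homeomorphisms of the real line},
Invent. Math. \textbf{79} (1985), 485--498.

\bibitem{BO} N. P. Brown and N. Ozawa,
\emph{C*-algebras and finite-dimensional approximations},
Grad. Stud. Math. \textbf{88}, Amer. Math. Soc., 2008.

\bibitem{BG} C. Bruce and S. Geffen,
\emph{C*-selflessness and $\cZ$-stability for Thompson's group $F$},
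arXiv:2610.28473.

\bibitem{CT} E. J. Cand\`es and T. Tao, \emph{Decoding by linear programming},
IEEE Trans. Inform. Theory \textbf{51} (2005), 4203--4215.

\bibitem{CFP} J. W. Cannon, W. J. Floyd and W. R. Parry,
\emph{Introductory notes on Richard Thompson's groups},
Enseign. Math. (2) \textbf{42} (1996), 215--256.

\bibitem{Cascioli} A. Cascioli,
\emph{C*-selflessness for free Burnside groups}, arXiv:2611.17285.

\bibitem{CE} M.-D. Choi and E. G. Effros,
\emph{The completely positive lifting problem for C*-algebras},
Ann. of Math. (2) \textbf{104} (1976), 585--609.

\bibitem{Dykema} K. J. Dykema,
\emph{Simplicity and the stable rank of some free product C*-algebras},
Trans. Amer. Math. Soc. \textbf{351} (1999), 1--40.

\bibitem{ERS} G. A. Elliott, L. Robert and L. Santiago,
\emph{The cone of lower semicontinuous traces on a C*-algebra},
Amer. J. Math. \textbf{133} (2011), 969--1005.

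\bibitem{GGMT} M. Gerasimova, D. Gruber, N. Monod and A. Thom,
\emph{Asymptotics of Cheeger constants and unitarisability of groups},
J. Funct. Anal. \textbf{278} (2020), 108457.

\bibitem{Glasner} S. Glasner, \emph{Proximal flows},
Lecture Notes in Math. \textbf{517}, Springer, 1976.

\bibitem{Haagerup} U. Haagerup, \emph{Quasitraces on exact C*-algebras are traces},
C. R. Math. Rep. Acad. Sci. Canada \textbf{36} (2014), 67--92.

\bibitem{HaagerupNew} U. Haagerup,
\emph{A new look at C*-simplicity and the unique trace property of a group},
in \emph{Operator Algebras and Applications}, Abel Symp. \textbf{12},
Springer, 2016.

\bibitem{HP} U. Haagerup and G. Pisier,
\emph{Bounded linear operators between C*-algebras},
Duke Math. J. \textbf{71} (1993), 889--925.

\bibitem{HT} U. Haagerup and S. Thorbj{\o}rnsen,
\emph{Random matrices and $K$-theory for exact C*-algebras},
Doc. Math. \textbf{4} (1999), 341--450.

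\bibitem{Kennedy} M. Kennedy,
\emph{An intrinsic characterization of C*-simplicity},
Ann. Sci. \'Ec. Norm. Sup\'er. (4) \textbf{53} (2020), 1105--1119.

\bibitem{KP} D. Kerr and S. Petrakos,
\emph{Topological full groups and stable rank one}, arXiv:2607.04300.

\bibitem{LBMB} A. Le Boudec and N. Matte Bon,
\emph{Subgroup dynamics and C*-simplicity of groups of homeomorphisms},
Ann. Sci. \'Ec. Norm. Sup\'er. (4) \textbf{51} (2018), 557--602.

\bibitem{Omland} T. Omland,
\emph{$\cZ$-stable and selfless inclusions for the infinite braid group},
arXiv:2609.38596.

\bibitem{OAIQT} OpenAI,
\emph{A counterexample to Kaplansky's quasitrace conjecture and failure of
tensor-product stable finiteness}, preprint, 2026,
\url{https://github.com/openai/math}.

\bibitem{OAIKR} OpenAI, \emph{The Kirchberg--R{\o}rdam character criterion},
preprint, 2026, \url{https://github.com/openai/math}.

\bibitem{OAIF} OpenAI, \emph{Thompson's group $F$ is nonamenable},
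preprint, 2026, \url{https://github.com/openai/math}.

\bibitem{OAIDixmier} OpenAI,
\emph{Unitarizability implies amenability for discrete groups},
preprint, 2026, \url{https://github.com/openai/math}.

\bibitem{Ozawa} N. Ozawa,
\emph{Proximality and selflessness for group C*-algebras}, arXiv:2508.07938.

\bibitem{RobertSelfless} L. Robert, \emph{Selfless C*-algebras},
Adv. Math. \textbf{478} (2025), 110409.

\bibitem{RobertComparison} L. Robert,
\emph{Strict comparison and selflessness}, arXiv:2609.15776.

\bibitem{Rordam} M. R{\o}rdam,
\emph{The stable and the real rank of $\cZ$-absorbing C*-algebras},
Internat. J. Math. \textbf{15} (2004), 1065--1084.

\bibitem{Sato} Y. Sato,
\emph{Actions of amenable groups and crossed products of $\cZ$-absorbing
C*-algebras}, Adv. Stud. Pure Math. \textbf{80} (2019), 189--210.

\bibitem{STW} C. Schafhauser, A. Tikuisis and S. White,
\emph{Nuclear C*-algebras: 99 problems}, arXiv:2506.10902.

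\bibitem{SzaboSSA} G. Szab\'o,
\emph{Strongly self-absorbing C*-dynamical systems},
Trans. Amer. Math. Soc. \textbf{370} (2018), 99--130; corrigendum,
\textbf{373} (2020), 7527--7531.

\bibitem{SzaboSI} G. Szab\'o, \emph{Equivariant property (SI) revisited},
Anal. PDE \textbf{14} (2021), 1199--1232.

\bibitem{ThW} H. Thiel and W. Winter,
\emph{The generator problem for $\cZ$-stable C*-algebras},
Trans. Amer. Math. Soc. \textbf{366} (2014), 2327--2343.

\bibitem{TW} A. S. Toms and W. Winter, \emph{Strongly self-absorbing C*-algebras},
Trans. Amer. Math. Soc. \textbf{359} (2007), 3999--4029.

\bibitem{Vig} I. Vigdorovich, \emph{Selfless reduced C*-algebras of linear groups},
Proc. Lond. Math. Soc. (3) \textbf{133} (2026), e70180.

\bibitem{VDN} D. V. Voiculescu, K. J. Dykema and A. Nica,
\emph{Free random variables}, CRM Monogr. Ser. \textbf{1}, Amer. Math. Soc., 1992.

\end{thebibliography}
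\end{document}
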